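# Surface sums in high-dimensional large-$N$ lattice Yang–Mills: Cancellations, critical point and branched polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar surface sums that represent Wilson loop expectations in large-$N$ lattice Yang–Mills theory on $\mathbb Z^d$. In every dimension, we show that the surfaces cancel unless each direction transverse to the loop is paid for by four extra plaquettes. For all large $d$, we solve the model by a convergent expansion and determine its critical behavior. Ordered by area, the surface sum of a plaquette has radius of convergence $(1+o(1))(128/(3125d))^{1/4}$, whereas earlier bounds were of order at most $1/d$. Its dominant singularity is the square root characteristic of branched polymers, and the area law persists at the critical point. This proves, for the planar theory, a prediction made by Drouffe, Parisi and Sourlas in 1979.

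## 1 Introduction

### 1.1 Overview and informal statement of the main results

Since the work of 't Hooft [tH74], gauge theories with many colors have been expected to be theories of planar surfaces. On $\mathbb Z^d$, at small inverse coupling $\beta$, this has been proved. Chatterjee [Cha19] and Jafarov [Jaf16] wrote the large-$N$ Wilson loop expectation $\phi(\ell)$ as a sum over string trajectories. Following the finite-$N$ expansion of Cao, Park and Sheffield [CPS23], Borga, Cao and Shogren-Knaak [BCS24] wrote it as a *surface sum*
$$\phi(\ell)=\sum_M w(M)\,\beta^{\operatorname{area}(M)}$$
over planar maps spanning the loop $\ell$. A dual representation goes back to Kostov [Kos84].

The weights have both signs, so little can be read from this formula until one knows what cancels. For $d=2$ this was settled in [BCS25] (see also [BG18]): finitely many terms survive. For $d\ge3$ infinitely many survive, and [BCS25, Section 1.5] asks for a finer understanding of the cancellations.

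A second question comes with any model of random maps: where is its critical point, and what is its universality class? Large surfaces matter only at that point, so it is where one would look for a scaling limit.

Our first result concerns the cancellations. The other two answer the second question in high dimension.

**Theorem 1.1** (informal). *In any dimension, surfaces using $k$ directions that the loop does not use cancel, unless their area exceeds the minimal area by at least $4k$.*

**Theorem 1.2** (informal). *For large $d$, every surface sum is given by a convergent expansion with rational coefficients. At leading order, a minimal surface of area $A$ has weight $u^A$, where $u=\beta+2du^5$.*

**Theorem 1.3** (informal). *For large $d$, the model has a critical point $\beta_d\sim(128/(3125d))^{1/4}$. The plaquette susceptibility diverges there with exponent $1/2$, and the string tension stays positive.*

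Drouffe, Parisi and Sourlas [DPS79] predicted this picture, including the constant $128/3125$, by summing the trees of cubes that dominate each fixed order as $d\to\infty$; see also [DZ83]. They left open whether Wilson loops change behavior at the singular point. Their argument does not control the remaining surfaces uniformly in the order, which is the difficulty here. Durhuus, Fröhlich and Jónsson [DFJ84] studied the same phenomenon for planar lattice surfaces with positive weights, by arguments that use positivity.

To our knowledge, rigorous results on the large-$N$ Wilson theory in $d\ge3$ have been confined to $|\beta|=O(1/d)$ [Cha19, Jaf16, SZZ23, BCS24]. The recent work [Lem26] treats the heat-kernel action at sufficiently strong coupling. None of these locates a singularity.

Our results have two limits. First, they concern the surface sum itself. The gauge theory is expected to undergo a first-order transition at $\beta$ of order $1/d$ [DZ83], beyond which the surface sum describes the metastable continuation of the confining phase. We do not claim that it equals the limit of the Gibbs expectations there. Second, Theorems 1.2 and 1.3 need $d\ge d_0$, and we do not compute $d_0$.

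Section 2 proves the cancellation theorem. Section 3 bounds the dependence of the coefficients on $d$. Section 4 sums long strips of cubes exactly, and Section 5 completes the proofs.

### 1.2 Large-$N$ Wilson loop expectations as surface sums

The $\mathrm U(N)$ theory places a matrix $Q_e=Q_{e^{-1}}^{-1}$ on each edge. Its density with respect to Haar measure is proportional to $\exp(\beta N\sum_p\operatorname{Tr}Q_p)$, where $p$ runs over plaquettes with both orientations.

A **plaquette assignment** $K$ is a finite multiset of oriented plaquettes, and $\operatorname{area}(K)$ is its cardinality. In [BCS24], each pair $(\ell,K)$ receives a coefficient $c(\ell,K)$, a signed count of planar maps spanning $\ell$ and built from $K$. For $|\beta|\le\beta_0(d)$, Theorem 3.4 there shows that $\mathbb E[N^{-1}\operatorname{Tr}Q_\ell]$ converges, as $N$ and the volume grow, to
$$\phi(\ell)=\sum_{n\ge0}c_n(\ell)\beta^n,\qquad c_n(\ell)=\sum_{\operatorname{area}(K)=n}c(\ell,K).$$
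From now on, *surface sum* means this power series.

We call the coordinate axes **directions**. Up to translation, a loop is a word in the directions and their inverses. The plaquettes of **type** $ab$ are $[a,b]=aba^{-1}b^{-1}$ and its reverse. We write $|\ell|$ for the length of $\ell$. The **minimal area** $A=A(\ell)$ is the least number of conjugates of plaquettes whose product is $\ell$, and we assume $A\ge1$. We put
$$u=\phi([1,2]).$$
The letter $C$ denotes absolute constants.

### 1.3 Main results

#### 1.3.1 Main result 1: Cancellations in every dimension

**Theorem 1.4.** *Let $d\ge2$. Suppose that the plaquettes of $K$ use $k$ directions not used by $\ell$. If $c(\ell,K)\neq0$, then*
$$\operatorname{area}(K)\ge A(\ell)+4k.$$

The bound is attained by pushing a plaquette through $k$ successive cubes in new directions. An individual surface can reach a new direction with only two plaquettes.

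#### 1.3.2 Main result 2: A convergent solution in high dimension

**Theorem 1.5.** *There are rational functions $B_j(z)$ and $\Phi_j(\ell;z)$, $j=0,2,4,\dots$, independent of $d$ and with no poles other than $1/4$ and $1/2$, such that, as formal series,*
$$\beta=\sum_j u^{1+j}B_j(du^4),\qquad \phi(\ell)=\sum_j u^{A+j}\,\Phi_j(\ell;du^4).\tag{1.1}$$
*For $|z|\le1/5$ they satisfy $|B_j(z)|\le C^{1+j}$ and $|\Phi_j(\ell;z)|\le C^{|\ell|+A+j}$. In particular, for $d\ge d_0$ both series converge on $|u|\le(5d)^{-1/4}$. Moreover,*
$$B_0(z)=1-2z,\qquad B_2(z)=-40z^2-\frac{64z^3}{1-2z},\qquad \Phi_0(\ell;z)=c_A(\ell).$$

For example, let $\ell$ wind $n$ times around a simple loop of area $a$ in a coordinate plane. By [BCS25, Theorem 1.2], the leading term of (1.1) is $\frac{(-1)^{n+1}}n\binom{na-2}{n-1}u^{na}$. So the two-dimensional formula returns as $d\to\infty$, with $\beta$ replaced by $u$.

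#### 1.3.3 Main result 3: The critical point

**Theorem 1.6.** *For all $d\ge d_0$, the series $u(\beta)$ has radius of convergence*
$$\beta_d=\Big(\frac{128}{3125\,d}\Big)^{1/4}\Big(1-\frac{3}{5\sqrt{10d}}+O(1/d)\Big).$$

1. *Its only singularities on $|\beta|=\beta_d$ are square-root branch points at $\pm\beta_d$. For some $\alpha_d>0$,*
$$u(\beta)=u(\beta_d)-\alpha_d\sqrt{1-\beta/\beta_d}+O(\beta_d-\beta)\quad\text{as }\beta\uparrow\beta_d,$$
*and $c_n([1,2])\sim\alpha_d\,\pi^{-1/2}n^{-3/2}\beta_d^{-n}$ along odd $n$.*

2. *For every loop, $\sum_n|c_n(\ell)|\beta_d^n<\infty$, and*
$$|\phi(\ell)|\le C^{|\ell|}\,(Cd^{-1/4})^{A(\ell)}\qquad\text{for all }|\beta|\le\beta_d.$$

Thus $u'(\beta)$ diverges like $(\beta_d-\beta)^{-1/2}$, which is the branched-polymer exponent $\gamma=1/2$. Meanwhile the string tension stays above $\frac14\log d-C$. In high dimension, therefore, the critical point of the surface sum gives no continuum limit with finite string tension.

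### 1.4 Proof techniques and the master loop equation

#### 1.4.1 The master loop equation

Let $X$ be a locally finite graph with a locally finite family of loops $q$, called **faces**, each carrying a formal coupling $\beta_q$. Put independent Haar unitaries on the edges. The limits of joint cumulants
$$\kappa(\ell_1,\dots,\ell_m)=\lim_{N\to\infty}N^{m-2}\operatorname{Cum}(\operatorname{Tr}Q_{\ell_1},\dots,\operatorname{Tr}Q_{\ell_m})$$
exist [Col03]. Define
$$\phi(\ell)=\sum_{n\ge0}\frac1{n!}\sum_{q_1,\dots,q_n}\beta_{q_1}\cdots\beta_{q_n}\,\kappa(\ell,q_1,\dots,q_n).\tag{1.2}$$
This is the coefficientwise large-$N$ limit of the Wilson loop expectation. In this limit, expectations of products of normalized traces factorize.

Integration by parts (see [CGM09]) gives $\phi(\emptyset)=1$ and, for a loop $e\pi$ with first edge $e$,
$$\begin{aligned}\phi(e\pi)={}&\sum_{\pi=\pi_1e^{-1}\pi_2}\phi(\pi_1)\phi(\pi_2)-\sum_{\pi=\pi_1e\pi_2}\phi(e\pi_1)\phi(e\pi_2)\\&+\sum_{q=\rho e^{-1}}\beta_q\,\phi(\rho\pi)-\sum_{q=e\rho}\beta_q\,\phi(e\rho e\pi).\end{aligned}\tag{1.3}$$
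The last two sums run over cyclic rotations of faces. The four operations are the negative and positive splittings and deformations.

Equation (1.3) determines $\phi$, by induction on degree and then on length. The coefficients $c(\ell,K)$ obey the same recursion [BCS24, Theorem 3.6]. Hence $c(\ell,K)$ is the coefficient of $\prod_p\beta_p^{K(p)}$ in (1.2), with the plaquettes of $\mathbb Z^d$ as faces.

#### 1.4.2 Proof techniques

Planar coefficients do not change when we pass to a covering graph. On the Cayley graph of a suitable right-angled Artin group, large families of holonomies are exactly independent. This gives Theorem 1.4.

We never estimate the surviving surfaces one at a time. Instead, $c_n(\ell)$ is a polynomial in $d$ whose coefficients are bounded exponentially in $n$, before any cancellation. Theorem 1.4 bounds its degree. These two facts already give convergence when $d\beta^4$ is small.

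To reach the critical point, we expand in $u$ rather than in $\beta$. This removes the trees of cubes and leaves long strips of cubes as the only unbounded structures at each order $j$. Summing the strips shows that each order is a rational function of $du^4$, of degree linear in $j$. A bound on a small disc then extends to a disc containing the critical point.

## 2 Contributions from plaquette assignments with too many directions are trivial

### 2.1 Changing the underlying graph

**Lemma 2.1.** *Let $X'\to X$ be a regular covering under which all faces lift to loops, and give each lift the coupling of its image. Then $\phi_X(\ell)=\phi_{X'}(\ell')$ if $\ell$ lifts to a loop $\ell'$, and $\phi_X(\ell)=0$ otherwise.*

*Proof.* It suffices to check that the proposed values satisfy (1.3) on $X$. A deformation does not change whether a loop lifts, and deformations correspond bijectively under lifting. Both pieces of a splitting lift exactly when $\ell$ lifts and the two chosen occurrences lift to the same edge. ∎

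Let $H$ be a graph whose vertices are directions. Let $X_H$ be the Cayley graph of the group generated by the directions, in which two generators commute when they are adjacent in $H$. If the only plaquettes with nonzero coupling have types in $H$, Lemma 2.1 lets us compute on $X_H$.

We use one standard fact about reduced words in these groups [Ch07]. The graph $X_H$ is bipartite, and at any vertex, the edges leading closer to the identity have distinct directions that are pairwise adjacent in $H$.

We also use two elementary vanishing rules.

- **Balance.** The cumulant $\kappa$ vanishes unless every edge is traversed equally often in both orientations. To see this, multiply its matrix by a phase.
- **Free edges.** Suppose an edge of a plaquette $q$ lies on no loop of the collection other than $q^{\pm1}$. Then $Q_q$ is independent of the other holonomies. So $\kappa$ vanishes unless all the loops are $q^{\pm1}$.

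Balance has a consequence that we call **parity**. In a nonzero term of $\phi(\ell)$, the number of plaquettes of type $ab$ is congruent modulo $2$ to the signed area of the projection of $\ell$ on the $ab$-plane.

### 2.2 Independence of blocks

Partition the edges of $H$ into classes, and write $V(T)$ for the vertex set of a class $T$. Call the partition **closed** if

- the three edges of every triangle lie in one class, and
- each class $T$ contains all edges of $H$ with both ends in $V(T)$.

A **block** of class $T$ is the subgraph of $X_H$ spanned by a coset of the subgroup generated by $V(T)$, with edges in the directions $V(T)$.

**Proposition 2.2.** *Fix a closed partition and finitely many distinct blocks $Y$. Let $F_Y$ be a bounded gauge-invariant function of finitely many edges of $Y$. Under Haar measure, for every $N$,*
$$\mathbb E\prod_YF_Y=\prod_Y\mathbb EF_Y.$$

*Proof.* Let $E_Y$ be the set of edges on which $F_Y$ depends. By gauge invariance, $E_Y$ has no vertex of degree one. We induct on $\sum_Y|E_Y|$, the case of constant functions being trivial.

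Choose a vertex $v$ of $\bigcup_YE_Y$ farthest from the identity, and an edge $e$ of this union at $v$, with direction $x$. All edges of the union at $v$ lead closer to the identity.

Suppose $e\in E_Y\cap E_{Y'}$, where the blocks have classes $T$ and $T'$. Then $E_Y$ has a second edge at $v$, with direction $a$, and $E_{Y'}$ has one with direction $b$. Both $xa$ and $xb$ are edges of $H$, so $xa\in T$ and $xb\in T'$. Either $a=b$ or $xab$ is a triangle. In both cases $T=T'$. Blocks of one class that share a vertex coincide, so $Y=Y'$.

Thus only one $F_Y$ depends on $Q_e$. Integrating over $Q_e$ replaces it by a gauge-invariant function of fewer edges with the same mean. ∎

### 2.3 Counting directions

Let $S$ be the set of directions of $\ell$. A pair of directions is **inner** if it is contained in $S$, and **outer** otherwise.

Let $M$ be a monomial in variables indexed by pairs, with even exponents on outer pairs. Its graph $H=H(M)$ consists of all inner pairs and the outer pairs that occur in $M$. The **weight** of an outer edge is half its exponent, and the edge is **thin** if its weight is $1$. Let $k$ be the number of vertices of $H$ outside $S$.

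The **components** of $H$ are the classes of the equivalence relation on edges generated by lying in a common triangle. Starting from the components, merge two classes whenever an edge of one has both ends in the vertex set of the other. The process ends with a closed partition. We say that $M$ is **tied** if the process can end with a single class.

Each component can be built from one edge, or from the complete graph on $S$, by steps of two kinds:

- a **vertex step** joins a new vertex to both ends of an existing edge;
- an **edge step** joins two existing vertices.

Indeed, while the component is incomplete, some triangle has one edge already built and another edge missing.

**Lemma 2.3.** *Let $M$ be tied, and let $\varepsilon$ be the total weight of the outer edges minus $2k$. Then*
$$\varepsilon=\#\{\text{edge steps}\}+\sum_{e\text{ outer}}(\operatorname{weight}(e)-1)+\sum_{\text{merges}}(2m-3),$$
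*where $m\ge2$ is the number of vertices shared by the two merged classes. In particular $\varepsilon\ge0$.*

*Proof.* Give the complete graph on $S$ total weight $2|S|-3$. For a class $T$, consider its total weight minus $2|V(T)|-3$. For a component, this equals its contribution to the first two terms. A merge adds the two values and a further $2m-3$. For the final class, the value is $\varepsilon$. ∎

*Proof of Theorem 1.4.* Let $M$ record the types of the plaquettes of $K$. Its outer exponents are even, by parity. By Lemma 2.1, $c(\ell,K)$ is a linear combination of cumulants of lifted loops on $X_H$. If $M$ is not tied, these loops lie in at least two blocks, and Proposition 2.2 makes every cumulant vanish. So $M$ is tied, and $K$ has at least $4k$ outer plaquettes by Lemma 2.3.

Next, induction on (1.3) shows that $\ell$ is a product of conjugates of plaquettes of $K$, each used at most as often as it occurs in $K$. Deleting the letters outside $S$ fixes $\ell$ and kills the outer plaquettes. Hence $K$ has at least $A(\ell)$ inner plaquettes. ∎

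## 3 Expansion in the dimension and in the plaquette expectation

### 3.1 The dimension as a parameter

Since $u=\beta+O(\beta^2)$, we may write $\beta=B(u)$ and $\phi(\ell)=\Phi(\ell;u)$.

**Lemma 3.1.** *The coefficient of $u^n$ in $\Phi(\ell;u)$ is a polynomial in $d$, whose coefficients are bounded by $C^{|\ell|+n}$. The same holds for $B(u)$, with the bound $C^n$.*

*Proof.* Apply Lemma 2.1 to the covering of the one-vertex graph by $\mathbb Z^d$, as in Eguchi–Kawai reduction [EK82]. Then (1.3) becomes a recursion on words. For a word $a\pi$, its deformation terms are
$$\beta\sum_b\big[\phi(bab^{-1}\pi)-\phi(aba^{-1}b^{-1}a\pi)\big].$$
We may let $b$ run over all $2d$ letters, because the bracket vanishes for $b=a^{\pm1}$.

Iterate the recursion until only empty words remain, treating each new letter $b$ as a variable. A term of order $\beta^n$ is described by a plane tree whose nodes are labeled by the four operations. The tree determines the lengths of all the words, starting from its leaves. It therefore also determines the positions of the splittings.

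Each splitting requires two letters to be equal or inverse. So the number of admissible values of the $n$ variables is $0$ or $(2d)^i$, for some $i\le n$ independent of $d$.

Deformations create at most $4n$ letters, so there are at most $|\ell|/2+2n$ negative splittings. A positive splitting raises the number of nonempty words by one, and only a negative splitting can lower it, by at most one. The tree thus has $O(|\ell|+n)$ nodes, and there are at most $C^{|\ell|+n}$ trees.

Consequently $\phi(\ell)$ is holomorphic and bounded by $C^{|\ell|}$ for complex $|d|\le1$ and $|\beta|\le1/C$. The series $u(\beta)$ is then invertible on a fixed disc, uniformly in $|d|\le1$. Cauchy's estimates in $(u,d)$ finish the proof. ∎

### 3.2 The Legendre transform

Give the plaquettes of type $e$ their own coupling $\beta_e$. Also add, as faces, the translates of all loops obtained from $\ell$ by reflections $a\mapsto a^{-1}$ and by reversal. Divide among them a total coupling $t$ per site, where $t^2=0$. The resulting $\phi$ is invariant under reflections and reversal.

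Let $f$ be the free energy per site. It is the sum of $\beta_{q_1}\cdots\beta_{q_n}\kappa(q_1,\dots,q_n)/n!$ over nonempty tuples of faces modulo translation. Let $u_e$ be the value of $\phi$ on a plaquette of type $e$. Then
$$\partial f/\partial\beta_e=2u_e,\qquad\partial f/\partial t=\phi(\ell).$$
In particular, $f$ can also be computed on $X_H$.

Regard $\Gamma=2\sum_e\beta_eu_e-f$ as a formal series in the $u_e$ and $t$. Then
$$\partial\Gamma/\partial u_e=2\beta_e,\qquad\partial\Gamma/\partial t=-\phi(\ell).$$

For outer $e$, parity shows that $f$ is even in $\beta_e$. Hence $u_e$ is $\beta_e$ times an invertible series, and truncating in $\beta_e$ is the same as truncating in $u_e$. If $G_e$ is the coefficient of $\beta_e^2$ in $f$, then $u_e=\beta_eG_e+O(\beta_e^3)$. Therefore
$$\Gamma=\Gamma|_{u_e=0}+u_e^2/G_e+O(u_e^4),\tag{3.1}$$
where $G_e$ is expressed in the other $u$-variables at $\beta_e=0$.

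We treat the two series in (1.1) together. Let $F$ be either $-\partial_t\Gamma$ or $\frac12\partial_{u_{12}}\Gamma|_{t=0}$. In the second case take $S=\{1,2\}$ and $A=1$. Setting all $u_e=u$ in $F$ gives $\Phi(\ell;u)$ or $B(u)$, respectively. Let $g(M)$ be the coefficient of a monomial $M$ in $F$, and define its **excess** by
$$j=\deg M-A-4k.$$

**Lemma 3.2.** *If $g(M)\ne0$, then $M$ is tied, $j$ is even, and $j\ge2\varepsilon\ge0$.*

*Proof.* Set to zero the variables outside $H(M)$. By Proposition 2.2, $f$ is a sum over the classes of any closed partition. The summands have disjoint sets of variables, and $t$ belongs to the class of the inner edges. The Legendre transform preserves this decomposition, so $M$ is tied.

In the $\beta$-variables, the inner degree of a term of $\phi(\ell)$ is at least $A$, as in the proof of Theorem 1.4. It is congruent to $A$ modulo $2$, by parity. Both facts survive the change of variables, and both are clear for $\beta_{12}$. ∎

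## 4 Summing over strips of cubes

Throughout this section we fix a monomial and its graph $H$. We set the other variables to zero and compute on $X_H$, modulo the cubes of the thin variables. The **link** of a vertex is the subgraph of $H$ induced on its neighbors.

### 4.1 Integrating out a direction

Let $x\notin S$ have only thin edges. A collection of plaquettes defines an **$x$-graph**. Its vertices are the edges of $X_H$ in direction $x$. A plaquette of type $xa$ is a directed step, labeled $a$, between its two $x$-edges. The $x$-graph lies in copies of the Cayley graph $X_L$, where $L$ is the link of $x$. Each label occurs at most twice.

In a nonzero term of $f$, balance decomposes the $x$-graph into simple cycles and doubled edges, with disjoint sets of labels. We note three facts.

- A simple cycle contains two labels that are adjacent in $L$.
- A doubled edge is a bridge, since no other step changes that coordinate.
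- A vertex with only one neighbor is a free edge of $X_H$.

So if there is at most one simple cycle, there is no doubled edge. The only exception is the term consisting of one plaquette and its reverse.

Suppose $L$ is a path. Labels that interlace along a cycle must be adjacent in $L$, and the interlacement graph of a simple cycle is connected. So the labels of a simple cycle form an interval $a_1,\dots,a_m$ of $L$. For $m=2,3,4$ there are $2,8,32$ such oriented cycles up to translation. Up to reflections and reversal, each is $[a_1,a_2]\cdots[a_{m-1},a_m]$.

For a path or cycle $\pi$, write $\beta_\pi$ for the product of the $\beta_{xa}$ along it. Primes on $f$, $\phi$ and $u_e$ refer to the model without the direction $x$.

**Lemma 4.1.**

(a) *The terms of $f$ whose $x$-graph is one simple cycle sum to $\sum_\gamma\beta_\gamma\phi'(\gamma)^2$, over oriented simple cycles modulo translation. If $x$ has at most three neighbors, then*
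$$f=f'+\sum_a\beta_{xa}^2+\sum_\gamma\beta_\gamma\,\phi'(\gamma)^2.$$

(b) *Let $x\rho x^{-1}\tau$ be a loop, where $\rho$ and $\tau$ avoid $x$. The terms of $\phi(x\rho x^{-1}\tau)$ whose $x$-graph is one simple path sum to*
$$\sum_\pi\beta_\pi\,\phi'(\rho\pi^{-1})\,\phi'(\pi\tau),$$
*over simple paths $\pi$ in $X_L$ with the same endpoints as $\rho$.*

*Proof.* No proper nonempty part of such a collection is balanced, so the cumulant in the primed model is a moment. Every $x$-edge occurs once in each orientation. We integrate these edges using
$$\int\operatorname{Tr}(PQ)\operatorname{Tr}(P'Q^{-1})\,dQ=\frac{\operatorname{Tr}(PP')}N,\qquad\int\operatorname{Tr}(PQP'Q^{-1})\,dQ=\frac{\operatorname{Tr}P\operatorname{Tr}P'}N.$$
What remains is the product of the traces along the two sides of the band of plaquettes, and its expectation factorizes. Finally, three labels can support at most one simple cycle. ∎

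A **thin leaf** is a vertex outside $S$ with exactly two edges, both thin.

**Lemma 4.2.** *The only monomials of $\Gamma$ with a thin leaf are $u_{xa}^2u_{xb}^2u_{ab}^2$, each with coefficient $-2$.*

*Proof.* Lemma 4.1(a) gives $G_{xa}=1+2\beta_{xb}^2(u'_{ab})^2$. At $\beta_{xa}=0$ we have $\beta_{xb}=u_{xb}$ and $u'_{ab}=u_{ab}$. Now apply (3.1). ∎

### 4.2 Opening and peeling a strip

For plaquettes $p,q$ based at the same vertex, put
$$\Psi(p,q)=\phi(pq)-\phi(p)\phi(q),\qquad D(p,q)=\phi(pq)^2-\phi(p)^2\phi(q)^2.$$
Thus $D=2\phi(p)\phi(q)\Psi+\Psi^2$. In the next two lemmas, each resulting expression is evaluated in the model with the extracted variables removed.

**Lemma 4.3** (opening).

(a) *Let $x\notin S$ have thin edges, and let its link be the path $a,y,b$. The coefficient of $u_{xa}^2u_{xy}^2u_{xb}^2$ in $\Gamma$ is $-8D([a,y],[y,b])$.*

(b) *Let $y,a\notin S$ have thin edges. Let the link of $y$ be the path $a',a,b,b'$, and that of $a$ be a path $b,y,a',a''$. The coefficient of $u_{ab}^2u_{ya}^2u_{yb}^2u_{ya'}^2u_{yb'}^2$ in $\Gamma$ is $-32D([a',a],[b,b'])$.*

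*Proof.* (a) Lemma 4.1(a) gives
$$G_{xa}=1+2\beta_{xy}^2(u'_{ay})^2+8\beta_{xy}^2\beta_{xb}^2\,\phi'([a,y][y,b])^2.$$
At $\beta_{xa}=0$ it also gives $\beta_{xy}^2=u_{xy}^2(1-4u_{xb}^2u_{yb}^2)$. Hence
$$G_{xa}-1=2u_{xy}^2u_{ay}^2+8u_{xy}^2u_{xb}^2\,D([a,y],[y,b]).$$
The square of this expression vanishes in our truncation, so (3.1) gives the claim.

(b) Consider a nonzero term of $f$ of degree two in $\beta_{ab}$, other than a plaquette with its reverse. If the label $b$ formed a doubled edge of the $a$-graph, the other three labels would support at most one simple cycle, and there would be a free edge. So $b$ lies on a simple cycle, interlaced with $y$.

The two plaquettes of type $ya$ therefore have different $b$-coordinates. It follows that $a$ and $b$ lie on a common simple cycle $\gamma$ of the $y$-graph. As $a'$ and $b'$ are not adjacent, $\gamma$ is the whole $y$-graph. By Lemma 4.1(a) applied to $y$, it contributes $\beta_\gamma\phi'(\gamma)^2$.

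Write $\gamma=p_1qp_2$. Here $q$ has type $ab$, and each of $p_1,p_2$ is either absent or a square of type $a'a$, $bb'$ respectively. By parity, we need each factor $\phi'(\gamma)$ only to first order in $\beta_{ab}$, and in $\beta_{aa'}$ if $p_1$ is present. We claim that, to this order,
$$\phi'(\gamma)=\beta_{ab}\,\phi'(p_1p_2).$$

In the $a$-graph of a term of $\phi'(\gamma)$, the only step labeled $b$ must be $q^{-1}$, because $b$ commutes with neither $a'$ nor $a''$. This step is a bridge. If $p_1$ is present, the only step labeled $a'$ lies on the side of $p_1$. If $p_1$ is absent, the labels $a',a''$ support at most one simple cycle.

In both cases, one side of the bridge carries nothing but doubled edges. Any such edges would produce a free edge, and the term would vanish on both sides of the claimed identity. So some $a$-edge of $q$ lies only on $\gamma$ and $q^{-1}$. Integrating it turns $N\operatorname{Tr}Q_\gamma\operatorname{Tr}Q_q^{-1}$ into $\operatorname{Tr}Q_{p_1p_2}$, which proves the claim.

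Put $P=u_{ya'}^2u_{aa'}^2$ and $P'=u_{yb'}^2u_{bb'}^2$. Summing over $\gamma$ gives
$$G_{ab}-1=2\beta_{ya}^2\beta_{yb}^2\Big(1+4P+4P'+16u_{ya'}^2u_{yb'}^2\,\phi'([a',a][b,b'])^2\Big).$$
At $\beta_{ab}=0$, Lemma 4.1(a) gives $\beta_{ya}^2\beta_{yb}^2=u_{ya}^2u_{yb}^2(1-4P)(1-4P')$. Therefore
$$G_{ab}-1=2u_{ya}^2u_{yb}^2\Big(1+16u_{ya'}^2u_{yb'}^2\,D([a',a],[b,b'])\Big),$$
and (3.1) concludes. ∎

**Lemma 4.4** (peeling).

(a) *Let $x\notin S$ have exactly two neighbors $y,w$, which are adjacent, and let the plaquette $q$ avoid $x$. Modulo $u_{xy}^2$ and $u_{xw}^3$,*
$$\Psi([x,y],q)=u_{xy}u_{xw}^2u_{yw}\sum_\pm\Psi([w^{\pm1},y],q).$$
*If $q$ avoids $w$, the two summands are equal.*

(b) *Let the link of $y\notin S$ consist of two disjoint edges $aa'$ and $bb'$. Modulo $u_{ya}^2$, $u_{yb}^2$, $u_{ya'}^3$ and $u_{yb'}^3$,*
$$\Psi([a,y],[y,b])=4u_{ya}u_{yb}u_{ya'}^2u_{yb'}^2\,D([a',a],[b,b']).$$

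*Proof.* In both parts we integrate out the indicated direction. Its graph consists of a simple path joining the two edges of the loop in that direction, together with cycles. The labels left over by the path are pairwise nonadjacent. So any additional cycles are doubled edges, and they produce a free edge. Lemma 4.1(b) therefore gives the whole sum. For the same reason, loops avoiding that direction are unaffected by it in our truncation.

(a) The paths are $y$ and $w^{\pm1}yw^{\mp1}$. Thus
$$\phi([x,y]q)=\beta_{xy}\phi'(q)+\beta_{xy}\beta_{xw}^2u_{yw}\sum_\pm\phi'([w^{\pm1},y]q).$$
Taking $q$ empty gives $u_{xy}=\beta_{xy}(1+2\beta_{xw}^2u_{yw}^2)$. Now subtract $u_{xy}\phi(q)$. The last assertion follows by reflecting $w$.

(b) The loop is a rotation of $y(a^{-1}b)y^{-1}(b^{-1}a)$. Each of the two steps $a^{-1}$ and $b$ is either taken directly or replaced by one of two detours around a square. Hence $\phi([a,y][y,b])$ equals
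$$\beta_{ya}\beta_{yb}\Big(1+2\beta_{ya'}^2u_{aa'}^2+2\beta_{yb'}^2u_{bb'}^2+4\beta_{ya'}^2\beta_{yb'}^2\,\phi'([a',a][b,b'])^2\Big).$$
Subtract $u_{ya}u_{yb}=\beta_{ya}\beta_{yb}(1+2\beta_{ya'}^2u_{aa'}^2)(1+2\beta_{yb'}^2u_{bb'}^2)$. ∎

### 4.3 Runs of triangles

We now locate the strips in $H$.

- A triangle is **regular** if its edges are thin, one of them lies in no other triangle, and the other two each lie in exactly one other triangle. The first is its **rim edge**. The other two are its **rungs**, and they meet at its **apex**.
- A vertex outside $S$ is **plain** if its link is a path with at least three vertices and all triangles containing it are regular.
- A regular triangle is **free** if both ends of its rim edge are plain.
- A **run** is a maximal chain of free triangles in which consecutive triangles share a rung.

In a tied monomial no run closes into a cycle. Such a run would be a component sharing at most one vertex, a common apex, with the other components.

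The rim edges of a run form two paths, its **rims**. The run splits into **fans**, which are maximal stretches with a common apex. Let their lengths be $n_1,\dots,n_s$. A rim vertex in the interior of a fan has degree $3$. For $1<i<s$, the apex of the $i$-th fan is plain and has degree $n_i+3$.

We consider two moves on a run.

- **(A)** Change the length of a fan from one value at least $4$ to another value at least $4$.
- **(B)** If $s\ge9$, replace $(n_4,\dots,n_{s-3})$ by any sequence of at least three positive integers, keeping the parity of $s$.

These moves create no triangles outside the run, and they change links only by altering the lengths of subpaths. So they preserve the excess and the other runs, and they carry the given run to a run.

**Proposition 4.5.** *If a move turns $M$ into $M'$ and adds $\delta\in\mathbb Z$ vertices, then $g(M')=2^\delta g(M)$.*

*Proof.* To two rungs $vw$ and $v'w'$, with $v$ and $v'$ on the same rim, attach the quantity $\Psi([v,w],[w',v'])$. By reversal symmetry, it does not matter which rim is named first. Lemmas 4.3 and 4.4 respect this convention. Lemma 4.4(a) moves one rung outward by a triangle and applies on either side, by cyclic and reversal symmetry.

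The quantity $\Psi$ is odd in each of its two rung variables, so we need it only to first order in each. Whenever one more peeling step is possible, $\Psi$ is divisible by the square of a thin variable. Then $\Psi^2$ does not contribute. This will always be the case below, so we may replace $D$ by $2\phi(p)\phi(q)\Psi$.

Each application of the two lemmas now removes one vertex. The numerical factors are as follows.

| Step | 4.3(a) | 4.3(b) | 4.4(a) | 4.4(b) |
|---|---|---|---|---|
| Factor | $-16$ | $-64$ | $2$ | $8$ |

For (A), let $e$ and $e'$ be the second and the next-to-last rungs of the fan, and suppose that $n\ge1$ vertices lie strictly between them. Open at one of these vertices by Lemma 4.3(a), and peel outward by Lemma 4.4(a). The coefficient in $\Gamma$ of the variables strictly between the two rungs is
$$-8\cdot2^n\,u_eu_{e'}\Psi(e,e').$$

For (B), let $e$ precede the last triangle of the third fan, and let $e'$ follow the first triangle of fan $s-2$. The vertices from $e$ to $e'$ are plain and distinct. Again let $n$ count those strictly between the two rungs. There are two cases.

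- Some middle fan has length at least $2$. Open it by Lemma 4.3(a), peel to its two ends, and remove its apex by Lemma 4.4(b).
- All middle fans have length $1$. Open at the apex of the fifth fan by Lemma 4.3(b).

In either case, continue peeling to $e$ and $e'$. The result is
$$-32\cdot2^n\,u_eu_{e'}\Psi(e,e').$$

For both moves, $\Psi(e,e')$ is evaluated with the part between the rungs deleted. The parity of $s$ fixes which ends of $e$ and $e'$ share a rim. Thus only the factor $2^n$ changes under a move. Differentiating in $t$ or $u_{12}$ gives the statement for $g$. ∎

**Lemma 4.6.** *If $g(M)\ne0$ and $M$ has excess $j$, then $H(M)$ has at most $C(j+|S|)$ runs, and at most $C(j+|S|)$ vertices lie on no run.*

*Proof.* Put $m=j+|S|$. By Lemma 4.2 we may assume there is no thin leaf. Build the components as in Section 2.3, and mark

- the vertices of $S$;
- the ends of starting edges, of edges added by edge steps, and of edges of weight greater than one;
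- the vertices that belong to several components.

By Lemmas 2.3 and 3.2, there are $O(m)$ pairs consisting of a marked vertex and a component containing it.

The triangles created by vertex steps form a forest. Here a triangle is a child of another if it is built on one of the two edges created with that other triangle. The new vertex of a childless triangle is marked, since it would otherwise be a thin leaf. So the forest has $O(m)$ leaves.

Call a triangle of the forest *special* if it is a root, does not have exactly one child, or has a marked new vertex. Call a vertex special if it is marked or lies on a special triangle. There are $O(m)$ special triangles and vertices. The other triangles of the forest form $O(m)$ strips. In each strip, the special vertices are exactly those on the first and last rungs.

A nonspecial vertex has all its neighbors in its strip, and its link is a path. Indeed, any further edge between its neighbors would join two marked vertices. Marked vertices of the strip lie on the first rung, whose ends are already adjacent.

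Hence an edge with a nonspecial end is thin and lies only in triangles of the strip. It follows that, with boundedly many exceptions per strip, the triangles are regular and the vertices are plain. Each vertex is an end of at most two rim edges of the strip. So all but boundedly many triangles of each strip are free.

Every nonspecial vertex is created by a triangle of a strip. A free triangle outside the strips has only special vertices, and a plain vertex is an end of just two rim edges. So there are $O(m)$ such triangles. Both bounds follow. ∎

### 4.4 Rationality at each order

Let $g_{j,k}$ be $1/k!$ times the sum of $g(M)$ over the monomials of excess $j$ whose vertices outside $S$ form a fixed set of size $k$. Put $R_j(z)=\sum_kg_{j,k}z^k$.

**Proposition 4.7.** *We have*
$$R_j(z)=\frac{P_j(z)}{\big((1-2z)(1-4z)\big)^{m_j}},$$
*where $P_j$ is a polynomial and $m_j,\ \deg P_j\le C(j+|S|)$.*

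*Proof.* Apply moves until every run is as short as possible. By (B), a run with at least nine fans keeps its first and last three fans, and has three or four middle fans of length one. By (A), every fan has length at most four.

The resulting monomial $M_0$ is determined by $M$ up to isomorphism. If $g(M)\neq0$, then $g(M_0)\ne0$ by Proposition 4.5. Its runs have bounded length, so by Lemma 4.6 it has $k_0\le C(j+|S|)$ vertices outside $S$. There are finitely many such $M_0$ up to isomorphism.

The monomials that reduce to $M_0$ are obtained by independently choosing the shortened fan lengths and middle sequences, modulo the automorphisms of $M_0$ that fix $S$ pointwise. Each added vertex carries the weight $y=2z$, by Proposition 4.5. A fan of length four contributes the factor $(1-y)^{-1}$. A middle part with $i\in\{3,4\}$ fans contributes
$$y^{-i}\sum_{n\ge0}\Big(\frac y{1-y}\Big)^{i+2n}=\frac{(1-y)^{2-i}}{1-2y}.$$
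So the contribution of $M_0$ is $g(M_0)z^{k_0}/|\operatorname{Aut}M_0|$ times $O(j+|S|)$ such factors. Now sum over $M_0$. ∎

## 5 The solution and its critical point

### 5.1 Convergence of the expansion

*Proof of Theorem 1.5, apart from the formula for $B_2$.* Put $r=|S|$. Choosing the new directions in $\mathbb Z^d$ gives
$$F=\sum_{j,k}g_{j,k}\,(d-r)(d-r-1)\cdots(d-r-k+1)\,u^{A+j+4k}.$$
The product of $k$ factors equals $\sum_ie_i(k)d^{k-i}$. Here $e_i$ is a polynomial in $k$ of degree at most $2i$ that vanishes at the integers $0\le k<i$. With $z=du^4$, we obtain
$$F=\sum_ju^{A+j}F_j(z),\qquad F_j(z)=\sum_{0\le i\le j/4}z^{-i}\,e_i(z\partial_z)\,R_{j-4i}(z).$$
The function $F_j$ has no pole at $0$. It again has the form in Proposition 4.7, with a larger constant $C$.

The coefficient of $z^k$ in $F_j$ is the coefficient of $d^ku^{A+j+4k}$ in $F$. By Lemma 3.1,
$$|F_j(z)|\le C^{|\ell|+A+j}$$
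on a disc $|z|\le\rho$, with $\rho>0$ absolute. For $F=B$ we read $|\ell|=4$.

The numerator of $F_j$ obeys a bound of the same form on this disc, and its degree is at most $C(j+|\ell|)$. By Cauchy's estimates for its coefficients, it obeys such a bound on $|z|\le1/5$. On that disc, $|(1-2z)(1-4z)|\ge3/25$. This proves the bounds on $B_j$ and $\Phi_j$. Convergence follows once $C(5d)^{-1/4}<1$.

If $j=0$ and $k\ge1$, Lemma 2.3 shows that $H$ is built by vertex steps alone, with thin outer edges. Its last vertex is then a thin leaf. Lemma 4.2 gives $\Phi_0=c_A(\ell)$ and $B_0=1-2z$. ∎

### 5.2 The first correction

*Proof of the formula for $B_2$.* Here $t=0$, so the lemmas of Sections 4.1 and 4.2 apply to every direction.

A monomial of excess $2$ has $\varepsilon=0$ or $\varepsilon=1$. If $\varepsilon=0$, then either it has a thin leaf, or $k=0$. In the first case it vanishes by Lemma 4.2. In the second it vanishes because $u=\beta$ when $d=2$ [BCS25, Theorem 1.2].

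So $\varepsilon=1$, the edge $12$ has exponent two in $\Gamma$, and no vertex has just two edges, both of exponent two. Call a graph built from an edge by vertex steps a *2-tree*. A 2-tree with at least three vertices has a vertex of degree two off any given edge. Lemma 2.3 leaves three possibilities.

- One edge has weight two. This is excluded by the fact just stated.
- There is one edge step. It must be the last step.
- Two components share two vertices, which are adjacent in one of them. That component must be a single edge.

Thus $H$ is a 2-tree together with an edge joining its only two vertices of degree two. Such a 2-tree is a strip. If the extra edge $e$ lies in no triangle, Lemma 4.1(a) at one of its ends gives $G_e=1$, and the coefficient vanishes. Otherwise the two ends of the strip have a common neighbor. Then $H$ is a wheel, with $n\ge3$ rim vertices.

We need two low-order values on three mutually adjacent directions $a,b,c$. Lemma 4.1(b) gives them as
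$$\phi([a,b][b,c])=u_{ab}u_{bc}(1+u_{ac}^2)+\cdots,\qquad\phi(abca^{-1}b^{-1}c^{-1})=2u_{ab}u_{bc}u_{ac}+\cdots,$$
where the omitted terms have degree at least two in $u_{ab}$ or $u_{bc}$, or at least three in $u_{ac}$.

For $n\ge4$, open the wheel at a rim vertex by Lemma 4.3(a), and peel $n-3$ times. The first value then shows that its coefficient in $\Gamma$ is $-16\cdot2^{n-3}=-2^{n+1}$.

For $n=3$, the graph is complete on four vertices. Apply Lemma 4.1(a) and (3.1) at one vertex. The squares do not contribute to this monomial. There are $24$ oriented hexagons of the first kind above and $8$ of the second kind. The coefficient is $-(24\cdot2+8\cdot4)=-80$.

Let $v=n+1=k+2$. For $n\ge4$ there are $v!/(2n)$ labeled wheels, and a fraction $4/v$ of them contain the edge $12$. Dividing their number by $k!$ gives $2$. Hence
$$B_2(z)=-\frac{80}{2!}z^2-\sum_{n\ge4}2^{n+2}z^{n-1}=-40z^2-\frac{64z^3}{1-2z}.\qquad∎$$

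### 5.3 The square-root singularity

*Proof of Theorem 1.6.* Put $\xi=d^{1/4}u$ and $\sigma=d^{1/4}\beta$. By Theorem 1.5, uniformly on $|\xi|\le5^{-1/4}$,
$$\sigma=h_d(\xi)=\xi-2\xi^5+d^{-1/2}\xi^3B_2(\xi^4)+O(1/d).$$
The function $h_d$ is holomorphic and odd, with real coefficients.

The limit $h(\xi)=\xi-2\xi^5$ has four nondegenerate critical points $\mathrm i^m\xi_c$, where $\xi_c=10^{-1/4}$. The critical values are $\mathrm i^m\sigma_c$, where
$$\sigma_c=\tfrac45\xi_c=(128/3125)^{1/4}.$$
The inverse of $h$ at the origin has nonnegative Fuss–Catalan coefficients. It maps $|\sigma|\le\sigma_c$ continuously into $|\xi|\le\xi_c$. On this closed disc it is analytic except at the four critical values, where it has square-root branch points.

Now let $d$ be large. Away from small neighborhoods of these four values, the implicit function theorem gives a nearby inverse of $h_d$, on a slightly larger disc. Near each $\mathrm i^m\xi_c$, the function $h_d$ has exactly one critical point, and it is nondegenerate. So the inverse continues into each neighborhood with a single square-root branch point, at the corresponding critical value. Its values stay in $|\xi|<5^{-1/4}$.

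By symmetry, these critical values lie on the real and imaginary axes. Since $B_2(1/10)=-12/25$, they are
$$\mathrm i^m\sigma_c\Big(1-(-1)^m\frac3{5\sqrt{10d}}+O(1/d)\Big).$$
The two real ones are strictly closer to the origin. This gives the formula for $\beta_d$ and the local expansion of $u$, where $\alpha_d>0$ because $h''(\xi_c)<0$. The asymptotics of the coefficients follow by singularity analysis [FS09, Chapter VI].

Finally, $\phi(\ell)=\Phi(\ell;u(\beta))$, and $\Phi(\ell;\cdot)$ is holomorphic on the range of $u$. So $\phi(\ell)$ has at worst the same two square-root singularities on $|\beta|=\beta_d$. Hence $c_n(\ell)=O(n^{-3/2}\beta_d^{-n})$. Summing the bounds of Theorem 1.5 over $j$, with $|u|\le(5d)^{-1/4}$, gives the area law. ∎
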